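\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Mob}{\mathsf{Mob}}
\newcommand{\Nil}{\mathsf{Nil}}
\newcommand{\Sol}{\mathsf{Sol}}
\newcommand{\dev}{\mathsf{dev}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bfseries Conformally Flat Covers of Three-Manifolds,\\ and Transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

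\begin{document}
\maketitle

\begin{abstract}
We prove that every closed orientable 3-manifold with no $\Nil$ or $\Sol$ summand has a finite cover admitting a flat conformal structure. Together with a theorem of Goldman, this determines which prime 3-manifolds are virtually conformally flat. The main step is a method for joining two hyperbolic pieces across an arbitrary gluing of their cusps, the case left open by Kapovich. As an application, we determine which prime 3-manifolds are virtually cross sections of the transition from hyperbolic to de Sitter geometry through the geometry of the lightcone.
\end{abstract}

\section*{Summary of Results}

Geometrization cuts a closed 3-manifold into pieces which carry different geometries, and these geometries do not fit together along the cutting tori. One motivation for transitional geometry is the hope of deforming the pieces, inside some larger geometry, until they do fit. Real projective geometry has been the usual setting \cite{CDW}. There Ballas, Danciger and Lee \cite{BDL} succeeded in joining hyperbolic pieces, for certain special gluings.

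Trettel's thesis \cite{Tr} develops transitions which need no ambient projective space. Its last example is the family of level sets of a Lorentzian quadratic form, which passes from hyperbolic space to de Sitter space through the lightcone over the conformal sphere. This is a transition of model spaces, and it is natural to ask which manifolds carry it. In dimension four, a cross section of the lightcone geometry is a 3-manifold with a flat conformal structure. So the question becomes a classical one: which closed 3-manifolds are conformally flat? We show that, up to finite covers, this one geometry describes almost all of them.

\begin{theorem*}[Conformally Flat Covers]
Let $N$ be a closed orientable 3-manifold, none of whose prime summands is modeled on $\Nil$ or $\Sol$. Then some finite cover of $N$ admits a flat conformal structure.
\end{theorem*}

\noindent
Goldman \cite{Go83} proved that closed $\Nil$ and $\Sol$ manifolds are never conformally flat, so the prime case is completely decided.

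\begin{corollary*}
A closed orientable prime 3-manifold has a conformally flat finite cover if and only if it is not modeled on $\Nil$ or $\Sol$.
\end{corollary*}

\begin{theorem*}[Cross Sections of the Transition]
Every $N$ as in the first theorem has a finite cover $N'$ such that $N'\times(0,\infty)$ carries a smooth transition from a hyperbolic structure, through a lightcone structure, to a de Sitter structure.
\end{theorem*}

Five of the eight Thurston geometries are conformally flat, and Kulkarni \cite{Kul} showed that conformal flatness is preserved by connected sum. Gromov, Lawson and Thurston \cite{GLT}, Kuiper \cite{Kui} and Kapovich \cite{Ka} found flat conformal structures on twisted circle bundles over hyperbolic surfaces; see also Luo \cite{Luo}. The closest earlier result is due to Kapovich \cite{Ka}. He proved the theorem above for Haken manifolds with non-solvable fundamental group in which no hyperbolic piece is glued to a hyperbolic or Euclidean piece, and conjectured that this restriction is unnecessary. He also showed that passing to a cover cannot be avoided. To our knowledge the general case has remained open since.

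Kapovich's structures are \emph{uniformizable}, meaning that they are quotients of domains in the sphere, and his conjecture asks for this property as well. Our structures are in general not uniformizable. We prove the existence statement in the conjecture and make no claim about its uniformizable form.

Two things stand in the way of joining hyperbolic pieces. The first is that cusps of different shapes have non-conjugate holonomy. We open both cusps slightly, so that their holonomies become loxodromic, and arrange that they differ only by rotations of finite order. They then agree in a finite cover. The second is that the two ends curve the wrong way. A collar joining them has annular cross sections immersed in the 2-sphere, and by Gauss--Bonnet these annuli would have negative area. We fix this by first grafting each piece along a quasi-Fuchsian surface which runs out every cusp. Grafting puts loops in the boundary of the annulus, and with these loops present the annulus can be built explicitly from hemispheres. The surfaces are supplied by Agol's theorem \cite{Ag}.

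\subsection*{Structure of the Paper}

Section \ref{sec:mobius} sets up the gluing of structures along tori. Section \ref{sec:graft} grafts the hyperbolic pieces, and Section \ref{sec:open} opens their cusps. Section \ref{sec:collars} builds the collars which join them. Section \ref{sec:seifert} treats Seifert pieces, following ideas of \cite{GLT,Ka}. Section \ref{sec:covers} proves the main theorem, and Section \ref{sec:apps} applies it to transitions.

\section{M\"obius Structures \& Gluing}\label{sec:mobius}

Let $\Mob$ be the group of all M\"obius transformations of $\Sph^3=(\C\times\R)\cup\{\infty\}$, including those which reverse orientation. By Liouville's theorem, a flat conformal structure on a 3-manifold is the same as a $(\Mob,\Sph^3)$ structure, or \emph{M\"obius structure}. On a manifold with boundary we assume that the structure extends across the boundary, which need only be $C^1$.

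We identify $\Sph^3\smallsetminus\{0,\infty\}$ with $\R\times\Sph^2$ by the coordinates
\[
(t,\theta,\phi)\longmapsto e^t\,(e^{i\theta}\cos\phi,\ \sin\phi)\in\C\times\R .
\]
Here $\theta$ is longitude, increasing to the east, and $\phi$ is latitude. Upper half space corresponds to the northern hemisphere. Translations in $t$ and rotations in $\theta$ are M\"obius transformations.

\begin{definition}
A \emph{model} for a torus $T$ consists of a plane with a free cocompact action of a finite index subgroup of $\pi_1T$, a homomorphism from this subgroup to $\Mob$, and an equivariant $C^1$ immersion $j$ of the plane into $\Sph^3$.

Let $T^*$ be a boundary torus of a M\"obius manifold, given as a finite cover of $T$. We say $T^*$ \emph{has this model} if some developing map restricts to $j\circ\iota$ on the universal cover of $T^*$, where $\iota$ is a diffeomorphism. We require that, on some finite index subgroup, $\iota$ is equivariant and the holonomy agrees with that of the model.
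\end{definition}

\noindent
The manifold then lies on one of the two sides of the model. Models let us work with each piece separately, in whichever finite cover is convenient for it.

\begin{proposition}[Assembly]\label{prop:assembly}
Let $N$ be a closed orientable irreducible 3-manifold, cut along tori into \emph{blocks}, which are its JSJ pieces and collars $T\times I$ of some of its JSJ tori. Suppose that each block has a finite cover with a M\"obius structure. Suppose also that each cutting torus has a model shared by all the boundary tori above it in these covers, with the two adjacent blocks lying on opposite sides. Then a finite cover of $N$ has a M\"obius structure.
\end{proposition}

\begin{proof}
The group $\pi_1N$ induces the full profinite topology on the fundamental groups of the JSJ pieces and tori \cite{He,WZ}. So $N$ has a finite regular cover $N'$ whose blocks cover the given covers, and whose cutting tori have groups contained in all the finite index subgroups appearing in the hypotheses. Pull the structures back to the blocks of $N'$. At each cutting torus, both boundary tori are identified with the quotient of the model plane by the same group. The blocks lie on opposite sides, so their structures join. The resulting gluing map induces the identity on $\pi_1$, and hence is isotopic to the gluing map of $N'$.
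\end{proof}

\begin{lemma}[Deformation]\label{lem:ET}
Let $Q$ be a compact M\"obius manifold with torus boundary components and developing pair $(\dev,\rho)$. Let $\rho'$ be sufficiently close to $\rho$. For each boundary torus $T$, let $j'$ be a $\rho'$-equivariant immersion of $\widetilde T$ which is sufficiently $C^1$-close to $\dev$ on a fundamental domain. Then $Q$ has a M\"obius structure with holonomy $\rho'$ in which the boundary tori have the models $j'$, and $Q$ lies on the same side of each as before.
\end{lemma}

\begin{proof}
The Ehresmann--Thurston principle \cite{CEG} gives a nearby developing map $\dev'$ with holonomy $\rho'$ on a slight enlargement of $Q$. Then $j'=\dev'\circ\iota$ for an equivariant embedding $\iota$ which is $C^1$-close to the inclusion of $\widetilde T$. Cut the enlargement along the resulting tori.
\end{proof}

\section{Grafting Cusps}\label{sec:graft}

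In this section $M$ is a compact oriented 3-manifold with nonempty boundary, whose interior is hyperbolic of finite volume. A slope $\kappa$ is given on each boundary torus, and its lifts to finite covers are also called $\kappa$.

\subsection{Surfaces with Prescribed Slopes}

Immersed surfaces with prescribed slopes are constructed in \cite{PW,CF}. We need one which is embedded and meets every cusp.

\begin{proposition}\label{prop:surface}
After replacing $M$ by a finite cover, there is a primitive class $\omega\in H^1(M;\Z)$, nonzero on every boundary torus, which is dual to a properly embedded oriented surface $\Sigma$ such that every component of $\Sigma$ is quasi-Fuchsian and every component of $\partial\Sigma$ has slope $\kappa$.
\end{proposition}

\begin{proof}
For large $m$, filling each cusp along $m\kappa$ gives a closed hyperbolic orbifold in which the cores of the filling are geodesics \cite{Th79}. Its group is virtually special \cite{Ag}, so its infinite cyclic subgroups are virtual retracts \cite{HW}. Hence it has a finite regular manifold cover in which one component of the preimage of each core is nonzero in rational homology. By regularity, every component is. A generic integral cohomology class of this cover is nonzero on all of these curves. Removing the curves leaves a finite cover of $M$, with a class $\omega_1$ that vanishes on $\kappa$ and is nonzero on each boundary torus.

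By Cooper, Long and Reid \cite{CLR}, a further finite cover has a nonzero class $\eta\in H^1(M;\Q)$ vanishing on the boundary. The Thurston norm \cite{Th86} of $\omega_1+s\eta$ is a piecewise linear function of $s$ with rational break points, and tends to infinity in both directions. So it has a break point. The corresponding class is not fibered, because the norm is linear near a fibered class. Let $\omega$ be its primitive integral multiple.

Among the norm minimizing surfaces dual to $\omega$ whose components all have negative Euler characteristic, choose $\Sigma$ with the largest number of boundary curves. This number is at most $3|\chi(\Sigma)|$. The surface is incompressible and boundary incompressible, and meets each boundary torus in curves of slope $\kappa$. If it had an accidental parabolic, the annulus theorem would give an embedded annulus, with interior disjoint from $\Sigma$, joining an essential non-peripheral curve of $\Sigma$ to $\partial M$ (compare \cite{CL}). Surgery along this annulus preserves the homology class and the Euler characteristic, creates no disk or annulus component, and adds two boundary curves. This contradicts the choice of $\Sigma$.

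By the theorem of Bonahon and Thurston \cite{Bon,Th79}, each component of $\Sigma$ is now quasi-Fuchsian, or is a fiber, or splits $M$ into two twisted $I$-bundles. In the last two cases all components of $\Sigma$ are parallel, so $\omega$ is fibered or zero. Thus all components are quasi-Fuchsian.
\end{proof}

\subsection{Looped Cusps}

\begin{definition}
Let $R>0$ and $\Pi>2R$, and let $w\ge2$ be an integer. The \emph{looped line} with these parameters is the following $C^1$ immersed curve $\gamma$ in the $(x,h)$ plane. It follows the line $h=R$ in the direction of increasing $x$. On reaching each point $(j\Pi,R)$, $j\in\Z$, it runs $w$ times clockwise around the circle of radius $R$ centered at $(j\Pi,0)$ before continuing.

The points $(j\Pi,0)$ are the \emph{marks} of $\gamma$, and $w$ is its \emph{weight}. Its \emph{inner side} is its right hand side, which is below the line and inside the circles.
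\end{definition}

\begin{proposition}[Looped Cusps]\label{prop:looped}
Some finite cover of $M$ has a M\"obius structure, with the holonomy of the complete hyperbolic metric, whose boundary tori have the following form. In upper half space coordinates $(x+iy,h)$ where the cusp group acts by translations and $\kappa$ translates in the $y$ direction, the torus develops onto the product of a looped line with the $y$ axis. The manifold lies on the inner side.
\end{proposition}

\begin{proof}
Take $\omega$ and $\Sigma$ from Proposition \ref{prop:surface}, and work in the interior of $M$. We may assume that in each cusp $\Sigma$ lifts to a union of vertical half planes $x=x_0$, which we call \emph{strands}.

\smallskip\noindent\emph{Grafting.}
Let $\Sigma_0$ be a component of $\Sigma$, with group $G$ and limit curve $\Lambda$. The M\"obius manifold $E=(\Sph^3\smallsetminus\Lambda)/G$ is the double of the Kleinian manifold of $G$, so it is homeomorphic to $\Sigma_0\times\Sph^1$ \cite{Ma}. The surface $\Sigma_0$ lifts to $\Hyp^3/G\subset E$, and cutting $E$ along it leaves a product $\Sigma_0\times I$. Cutting $M$ along $\Sigma_0$ and inserting this product changes the M\"obius structure, but changes neither the topology nor the holonomy. This is the usual $2\pi$-grafting; compare \cite{Go87}.

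Choose $R_1$ so large that the regions $h>R_1$ project to disjoint embedded cusps of $M$ in which $\Sigma$ is vertical. Increasing $R_1$, we may also assume that the regions
\[
(x-x_0)^2+h^2>R_1^2
\]
about the strands of each $\Sigma_0$ project to disjoint embedded ends of $E$, which meet $\Sigma_0$ only in these strands. These are the standard neighborhoods of the rank one cusps of a geometrically finite group. In the $(x,h)$ plane, grafting therefore cuts the half plane $h>R_1$ along the ray $x=x_0$ and in it inserts the exterior of a disk about $(x_0,0)$, slit along the same ray. A path crossing the ray from left to right now travels once clockwise around this disk before it returns to $M$.

\smallskip\noindent\emph{Spreading out the strands.}
Choose $f\colon M\to\R/\Z$ representing $\omega$, with $f^{-1}(0)=\Sigma$ and with $f$ depending only on $x$ in each cusp. On the universal cover of a cusp, a lift $\tilde f(x)$ is a nonzero linear function plus a bounded function. Let $k$ be a positive integer which lies in $\omega(\pi_1T)$ for every boundary torus $T$. Pass to the $k$-fold cyclic cover dual to $\omega$, and keep only the lift of $\Sigma$ on which $\tilde f\in k\Z$.

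In each cusp of this cover, the remaining strands fall into nonempty clusters $\{\tilde f=jk\}$, $j\in\Z$. By the choice of $k$, the cusp group permutes the clusters transitively. So all clusters in this cusp contain the same number $\nu\ge1$ of strands. After a shift of the $x$ coordinate, the $j$th cluster lies in $(j\Pi,j\Pi+b]$, where $b$ is independent of $k$ and $\Pi$ is proportional to $k$. Fix $R>R_1+b$, and then take $k$ so large that $\Pi>2R$ in every cusp.

\smallskip\noindent\emph{The boundary.}
Graft twice along each component of the remaining surface. The circle of radius $R$ about $(j\Pi,0)$ lies outside the disks of radius $R_1$ belonging to the $j$th cluster, and crosses their rays above height $R_1$. Follow the line $h=R$ to the top of this circle and then run clockwise around it. The path makes two turns in the sheets inserted at the first strand, then two in those inserted at the second, and so on. After $2\nu$ turns, continuing along the line $h=R$ brings it back into $M$ on the right of the cluster.

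So the looped line of weight $2\nu$ lifts to an embedded curve in the cross section of the grafted cusp. This curve crosses each cut once and is transverse to the outward direction in every sheet. It therefore defines a torus cutting off a product end, and we remove these ends.
\end{proof}

\section{Opening the Cusps}\label{sec:open}

\begin{lemma}\label{lem:prepare}
Every closed orientable prime 3-manifold which is not geometric has a finite cover $N$ with the following properties.
\begin{enumerate}
\item Each JSJ piece is hyperbolic, or is a product $F\times\Sph^1$ with $F$ of genus at least $3$. The fibers of adjacent product pieces are distinct slopes.
\item Each JSJ torus has a chosen slope $\kappa$, which is not the fiber of an adjacent product piece.
\item Each hyperbolic piece has a structure as in Proposition \ref{prop:looped} for these slopes.
\end{enumerate}
\end{lemma}

\begin{proof}
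By geometrization, in some finite cover every JSJ piece is hyperbolic or is Seifert fibered over a hyperbolic orbifold with boundary \cite{AFW}. Choose the slopes there. Each Seifert piece is finitely covered by a product as in (1), and each hyperbolic piece has a cover as in Proposition \ref{prop:looped}. Both properties pass to further finite covers. By \cite{He,WZ}, there is a finite cover of the closed manifold whose pieces cover all of these.
\end{proof}

\noindent
We fix such an $N$, with an orientation, until the end of Section \ref{sec:seifert}. For each JSJ torus $T$ we fix a surjection $d\colon\pi_1T\to\Z$ whose kernel is generated by $\kappa$. Homomorphisms on $\pi_1T$ are extended linearly to the plane $V=\pi_1T\otimes\R$.

\subsection{From Parabolic to Loxodromic}

Let $M$ be a hyperbolic piece, with orientation preserving developing map. We recall Thurston's deformation space \cite{Th79,NZ}. There is a holomorphic family of representations $\rho_a\colon\pi_1M\to\mathsf{PSL}(2,\C)$, with one small complex parameter $a_T$ for each cusp $T$, such that $\rho_0$ is the complete holonomy. After a conjugation depending continuously on $a$, an element $u\in\pi_1T$ acts by
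\begin{equation}\label{eq:affine}
z\longmapsto e^{a_T\zeta}z+\frac{e^{a_T\zeta}-1}{a_T},\qquad \zeta=\zeta_{T,a}(u).
\end{equation}
Here $\zeta_{T,a}\colon\pi_1T\to\C$ is a homomorphism depending holomorphically on $a$. When $a=0$ this map is the translation by $\zeta_{T,0}(u)$, and $\zeta_{T,0}$ is the cusp lattice. We write $\lambda_T=a_T\zeta_{T,a}$ for the complex length, and identify $V$ with $\C$ by $\zeta_{T,0}$. The coordinate $x$ of Proposition \ref{prop:looped} is then a nonzero multiple of $d$. A looped line is symmetric under $x\mapsto-x$, apart from its direction, so we may take this multiple to be positive.

\begin{proposition}\label{prop:open}
If $a$ is small and all $a_T\ne0$, then $M$ has a M\"obius structure in which each boundary torus $T$ has the model
\[
(t,\theta,\phi)=\bigl(\Re\lambda_T(v),\ \Im\lambda_T(v),\ |a_T|\,h\bigr).
\]
Here $(x,h)$ runs along the looped line of $T$, and $v\in V$ satisfies $x(v)=x$. The holonomy of $u\in\pi_1T$ adds $\lambda_T(u)$ to $t+i\theta$, and $M$ lies on the inner side.
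\end{proposition}

\begin{proof}
For $b\in\C\smallsetminus0$ define $\Psi_b\colon\C\times\R\to\C\times\R$ by
\[
\Psi_b(\zeta,h)=\left(\frac{e^{b\zeta}\cos(|b|h)-1}{b},\ \ |e^{b\zeta}|\,\frac{\sin(|b|h)}{|b|}\right).
\]
As $b\to0$, this converges to the identity in $C^1$ on compact sets. For $b=a_T$, it intertwines translation by $\zeta$ with the Poincar\'e extension of \eqref{eq:affine}. So the immersion
\[
(v,h)\longmapsto\Psi_{a_T}\bigl(\zeta_{T,a}(v),h\bigr)
\]
of the looped torus is $\rho_a$-equivariant, and converges to the original one as $a\to0$. Apply Lemma \ref{lem:ET}. Finally, the similarity $(z,h)\mapsto(bz+1,|b|h)$ carries $\Psi_b(\zeta,h)$ to the point with $t+i\theta=b\zeta$ and $\phi=|b|h$.
\end{proof}

\subsection{Matching the Holonomy}

Call a JSJ torus \emph{hyperbolic} if it has hyperbolic pieces on both sides, and \emph{mixed} if it has a hyperbolic piece on one side and a product on the other. A hyperbolic torus has two complex lengths $\lambda_1,\lambda_2$, one from each side. We number the sides so that the first cusp lattice $\zeta_1\colon V\to\C$ preserves a chosen orientation of $V$. The second lattice $\zeta_2$ then reverses it, since the two pieces induce opposite orientations on the torus.

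\begin{proposition}\label{prop:match}
For every large integer $n$, the parameters of all the hyperbolic pieces can be chosen nonzero and of size $O(1/n)$ so that
\begin{align*}
\lambda_1-\lambda_2&=\frac{2\pi i}{n}\,d &&\text{at each hyperbolic torus,}\\
\lambda(f)&=\frac{2\pi i}{n} &&\text{at each mixed torus, where $f$ is the fiber.}
\end{align*}
Moreover, $n$ times each complex length converges to an isomorphism $V\to\C$ as $n\to\infty$.
\end{proposition}

\begin{proof}
A hyperbolic torus contributes two complex equations and two unknowns, and a mixed torus contributes one of each. The left hand sides are holomorphic and vanish at $a=0$. Their derivative there is block diagonal, with blocks
\[
(a_1,a_2)\mapsto a_1\zeta_1-a_2\zeta_2\in\operatorname{Hom}(\pi_1T,\C),\qquad a\mapsto a\,\zeta(f)\in\C .
\]
Both are invertible. For the first, $\zeta_1$ and $\zeta_2$ induce opposite orientations, so are not complex multiples of one another. The inverse function theorem gives solutions $a=a^0/n+O(1/n^2)$.

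At a mixed torus $a^0\ne0$. At a hyperbolic torus $a_1^0\zeta_1-a_2^0\zeta_2=2\pi i\,d$ has real rank one. A complex multiple of $\zeta_1$ or $\zeta_2$ has real rank zero or two, so neither $a_1^0$ nor $a_2^0$ vanishes.
\end{proof}

At a hyperbolic torus, write $\lambda_j=\ell+i\theta_j$. The real parts agree, and so do $\theta_1(\kappa)$ and $\theta_2(\kappa)$. Since $\ell\wedge\theta_1>0>\ell\wedge\theta_2$, we have $\ell\wedge d>0$, and therefore $\ell(\kappa)\neq0$. Let $c=\theta_1(\kappa)/\ell(\kappa)$. Each $\vartheta_j=\theta_j-c\ell$ vanishes on $\kappa$, so it is a multiple of $d$, and $\ell\wedge\vartheta_j=\ell\wedge\theta_j$. Hence
\begin{equation}\label{eq:angles}
\vartheta_1=\frac{\alpha}{n}\,d,\qquad \vartheta_2=-\frac{2\pi-\alpha}{n}\,d
\end{equation}
for some $\alpha\in(0,2\pi)$. The same argument applied to the limits of $n\lambda_j$ shows that $\alpha$ converges to a point of $(0,2\pi)$ as $n\to\infty$.

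At a mixed torus, write $\lambda=\ell+i\theta$. Then $\ell(f)=0$ and $\kappa$ is not the fiber, so again $\ell(\kappa)\ne0$. Define $c$ and $\vartheta=\theta-c\ell$ in the same way. Then $\vartheta$ is a nonzero multiple of $d$ of size $O(1/n)$.

In both cases we now change coordinates on $\R\times\Sph^2$, replacing the longitude $\theta$ by $\theta-ct$. We call these \emph{untwisted coordinates}. They are not conformal, and are used only to write down equivariant local diffeomorphisms.

\begin{observation}\label{obs:parallel}
In untwisted coordinates, $u\in\pi_1T$ acts by translating $\R$ by $\ell(u)$ and rotating $\Sph^2$ by $\vartheta(u)$. The model of Proposition \ref{prop:open} is a product $\R\times\Gamma$, where $\Gamma$ is the image of a looped line under a map
\[
(x,h)\longmapsto(\text{longitude }Ax,\ \text{latitude }|a_T|h),\qquad A\neq0 .
\]
\end{observation}

\noindent
We call $\Gamma$ a \emph{looped parallel}. It runs just north of the equator, and turns $w$ times around a small ellipse at each of its marks. The marks are equally spaced along the equator, and the ellipses at consecutive marks are disjoint. Both the spacing and the ellipses have size $O(1/n)$. Traversed eastward, $\Gamma$ has clockwise loops and has $M$ on its right. An element with $d(u)=1$ advances $\Gamma$ by a whole number of marks, which does not depend on $n$.

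\section{Collars}\label{sec:collars}

By Observation \ref{obs:parallel}, building a collar is a two dimensional problem.

\begin{observation}\label{obs:strip}
Let $Z\cong\R\times[0,1]$ be a strip with a translation $\tau$, and let $k\geq1$. Let $\Phi\colon Z\to\Sph^2$ be an immersion such that $\Phi\circ\tau$ is $\Phi$ followed by the rotation $\vartheta(u_0)$, where $d(u_0)=k$. Then $(t,z)\mapsto(t,\Phi(z))$, read in untwisted coordinates, is the developing map of a M\"obius structure on the cover of $T\times I$ with group $d^{-1}(k\Z)$. An element $u$ of this group acts by $(t,z)\mapsto(t+\ell(u),\tau^{d(u)/k}z)$.
\end{observation}

\noindent
The quotient is a torus times an interval because $\ell(\kappa)\ne0$.

\subsection{Bubbling and Trimming}

We first build $Z$ as a spherical polygon with edges on the equator, and then adjust it by two operations. The first is a standard move for branched projective structures \cite{GKM,CDF}.

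\smallskip\noindent\textbf{Bubbling.}
Let $e$ be a boundary edge which maps to a short arc of the equator, with $Z$ to its north. Slit a copy of $\Sph^2$ along this arc and glue the southern bank of the slit to $e$. The result is homeomorphic to $Z$. The northern bank is a new boundary edge over the same arc, again with the surface to its north. The interior angle at each endpoint of $e$ has increased by $2\pi$. This may be repeated on the same edge any number of times.

\smallskip\noindent\textbf{Trimming.}
Let $\Gamma$ be a looped parallel of weight $w$. Suppose that a boundary line of $Z$ runs along the equator through the marks of $\Gamma$, with $Z$ to its north, and has interior angle $(2w+1)\pi$ at each mark. At each mark, remove the sector of $Z$ lying over the ellipse. Along each edge, remove the thin rectangle between the edge and the straight part of $\Gamma$.

The new boundary follows the top of a rectangle eastward to the top of an ellipse. It then runs clockwise through the angle $(2w+1)\pi-\frac\pi2-\frac\pi2=2\pi w$, and leaves along the next rectangle. Thus the new boundary maps onto $\Gamma$, and the trimmed surface lies on its outer side. Trimming is possible, and does not change the topology, provided that in each spherical piece of $Z$ the ellipses at distinct vertices are disjoint and each rectangle meets only the ellipses at its own ends.

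\subsection{Hyperbolic Tori}

\begin{proposition}\label{prop:HH}
Let $T$ be a hyperbolic torus and let $n$ be large. Some finite cover of $T\times I$ has a M\"obius structure whose boundary tori have the two models given by Propositions \ref{prop:open} and \ref{prop:match}, and which lies on the outer side of each.
\end{proposition}

\begin{proof}
We apply Observation \ref{obs:strip} with $k=2n$. If $d(u_0)=2n$, then by \eqref{eq:angles} the rotations $\vartheta_1(u_0)=2\alpha$ and $\vartheta_2(u_0)=2\alpha-4\pi$ agree. So the two holonomies agree on $d^{-1}(2n\Z)$.

Let $\Gamma_1,\Gamma_2$ be the two looped parallels. Suppose they have weights $w_1,w_2$, and advance by $p_1,p_2$ marks under an element with $d(u)=1$. We may rotate the second model about the vertical axis, as this commutes with its holonomy. So we may assume that the marks $x_i$ of $\Gamma_1$ and $y_i$ of $\Gamma_2$, for $i\in\Z$, have longitudes
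\[
x_i:\ \ \frac{i\,\alpha}{np_1},\qquad\qquad y_i:\ \ \frac\alpha2-\frac{i\,(2\pi-\alpha)}{np_2}.
\]
The $x_i$ move east and the $y_i$ move west. The element $u_0$ shifts their indices by $2np_1$ and $2np_2$.

\smallskip\noindent\emph{Corners.}
For $s\in\Z$ let $X_s=x_i$, where $i$ is whichever of $snp_1$ and $snp_1+1$ has the same parity as $s$. Define $Y_s$ from the $y_i$ and $p_2$ in the same way. We call these marks \emph{corners}. The element $u_0$ shifts $s$ by $2$, and consecutive corners are an odd number of marks apart. Modulo $2\pi$, and up to an error $O(1/n)$, the longitude of $X_s$ is $s\alpha$ and that of $Y_s$ is $(s+\frac12)\alpha$.

Recall that $\alpha$ stays in a compact subset of $(0,2\pi)$. So the triples $(X_s,Y_s,X_{s+1})$ and $(Y_s,X_{s+1},Y_{s+1})$ are in eastward cyclic order, and the distances between their points are bounded below independently of $n$.

\smallskip\noindent\emph{The polygon.}
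Write $[P,Q]$ for the arc of the equator running east from $P$ to $Q$. For each $s$ take three hemispheres, with boundaries divided as follows.
\[
\begin{array}{c|c|l}
\text{piece}&\text{hemisphere}&\text{sides}\\ \hline
\mathcal S_s&\text{southern}&[X_s,Y_s],\quad [Y_s,X_{s+1}],\quad [X_{s+1},X_s]\\
\mathcal N_s&\text{northern}&[Y_s,X_{s+1}],\quad [X_{s+1},Y_{s+1}],\quad [Y_{s+1},Y_s]\\
\mathcal B_s&\text{northern}&[X_s,X_{s+1}],\quad [X_{s+1},X_s]
\end{array}
\]
Glue $\mathcal S_s$ to $\mathcal N_s$ along $[Y_s,X_{s+1}]$, glue $\mathcal N_s$ to $\mathcal S_{s+1}$ along $[X_{s+1},Y_{s+1}]$, and glue $\mathcal B_s$ to $\mathcal S_s$ along $[X_{s+1},X_s]$. Combinatorially this is a strip triangulated in a zigzag, with a bigon attached to each edge of one boundary line. Every gluing joins a northern hemisphere to a southern one, so the natural map to $\Sph^2$ is an immersion in the interior.

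The free sides $[X_s,X_{s+1}]$ of the $\mathcal B_s$ form one boundary line, which runs east through all the $x_i$. The free sides $[Y_{s+1},Y_s]$ of the $\mathcal N_s$ form the other, which runs west through all the $y_i$. The strip lies to the north of both. Five pieces meet at each $X_s$, and three meet at each $Y_s$. So the interior angle at a corner is $(2r+1)\pi$, where $r=2$ on the first line and $r=1$ on the second. At every other mark it is $\pi$.

\smallskip\noindent\emph{Correcting the angles.}
Consider either boundary line, with its values of $r$ and $w$, and recall that $w\ge2\ge r$. The marks divide the line into short edges, and there is an odd number of these between consecutive corners. Bubble the successive edges between corners $s$ and $s+1$ the following numbers of times:
\[
0,\ w,\ 0,\ \dots,\ w,\ 0\quad(s\text{ even}),\qquad\qquad
w-r,\ r,\ w-r,\ \dots,\ r,\ w-r\quad(s\text{ odd}).
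\]
The two edges at a corner receive $w-r$ bubbles in total, and the two edges at any other mark receive $w$. So the angle is now $(2w+1)\pi$ at every mark.

\smallskip\noindent\emph{Trimming.}
The vertices of each piece are consecutive marks along one free side, together with corners lying a definite distance from that side and from each other. A free side is shorter than the equator by a definite amount, and the ellipses and the heights of the rectangles have size $O(1/n)$. So both boundary lines can be trimmed when $n$ is large. The resulting strip is bounded by $\Gamma_1$ and $\Gamma_2$, and lies on their outer sides. The construction is invariant under the shift $s\mapsto s+2$, which acts on both boundary curves as $u_0$ does. Observation \ref{obs:strip} now gives the collar.
\end{proof}

\subsection{Mixed Tori}

At a mixed torus we only need to remove the loops.

\begin{proposition}\label{prop:HS}
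Let $T$ be a mixed torus and let $n$ be large. Some finite cover of $T\times I$ has a M\"obius structure with the following boundary. One boundary torus has the model of Proposition \ref{prop:open}, with the collar on its outer side. The other has the model
\begin{equation}\label{eq:mixed}
v\longmapsto(t,\theta,\phi)=\bigl(\ell(v),\ \theta(v),\ \pi/4\bigr),
\end{equation}
with the collar on the side $\phi<\pi/4$.
\end{proposition}

\begin{proof}
Begin with the universal cover of the band $0\le\phi\le\pi/4$. The marks of the looped parallel divide its equatorial boundary into edges. Bubble every second edge $w$ times, so that the angle at each mark becomes $(2w+1)\pi$, and trim. This is invariant under a shift by any even number of marks, so Observation \ref{obs:strip} applies with $k=2$. The boundary at latitude $\pi/4$ is unchanged, and in the original coordinates it is \eqref{eq:mixed}.
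\end{proof}

\section{Seifert Pieces}\label{sec:seifert}

The complement of a round circle in $\Sph^3$ is conformally equivalent to $\Hyp^2\times\Sph^1$, where the second factor has length $2\pi$. We use two descriptions of this. Let $r_0$ be defined by $\sinh r_0=1$.

\begin{observation}\label{obs:H2S1}\leavevmode
\begin{enumerate}
\item Off the vertical axis, the flat metric is conformal to $(dt^2+d\phi^2)/\cos^2\phi+d\theta^2$. In the $\Hyp^2$ factor, $\phi=0$ is a geodesic with arclength $t$, and $\phi=\pi/4$ is a curve at distance $r_0$ from it.
\item In coordinates $(e^{i\varphi}\cos u,\ e^{i\varphi'}\sin u)$ on $\Sph^3\subset\C^2$, the round metric is conformal to $(du^2+\sin^2u\,d\varphi'^2)/\cos^2u+d\varphi^2$. In the $\Hyp^2$ factor, $\varphi'$ is the polar angle about the point $u=0$, and $u=\pi/4$ is the circle of radius $r_0$ about this point.
\end{enumerate}
\end{observation}

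Suppose that $T$ lies between product pieces with fibers $f$ and $f'$. Define $\varphi,\varphi'\colon\pi_1T\to\R$ by
\[
\varphi(f)=\varphi'(f')=\frac{2\pi}{n},\qquad \varphi(f')=\varphi'(f)=0,
\]
and give $T$ the model
\begin{equation}\label{eq:clifford}
v\longmapsto\tfrac1{\sqrt2}\bigl(e^{i\varphi(v)},\ e^{i\varphi'(v)}\bigr).
\end{equation}
The piece with fiber $f$ is to lie on the side $u>\pi/4$, and the piece with fiber $f'$ on the side $u<\pi/4$. Exchanging the two coordinates of $\C^2$ exchanges these roles. At a mixed torus, the product piece is to have the model \eqref{eq:mixed} and lie on the side $\phi>\pi/4$.

These models prescribe the rotation in the $\Sph^1$ factor along each boundary torus of a product piece. The prescribed rotations need not extend over the piece. As in \cite{GLT,Ka}, a small discrepancy can be absorbed by bending.

\begin{lemma}[Twisting]\label{lem:twist}
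Let $W$ be a compact surface of genus two with one boundary curve. For every sufficiently small $\eta\in\R$, there is a M\"obius structure on $W\times\Sph^1$ whose boundary has the model $v\mapsto(\ell(v),\theta(v),0)$, where
\[
\ell(\partial W)=1,\qquad\theta(\partial W)=\eta,\qquad\ell(\Sph^1)=0,\qquad\theta(\Sph^1)=2\pi,
\]
and which lies on the side $\phi>0$.
\end{lemma}

\begin{proof}
For $\eta=0$, give $W$ a hyperbolic metric with geodesic boundary of length one, and use Observation \ref{obs:H2S1}(1). The holonomy $\rho_0$ is trivial on the fiber. On $\pi_1W$ it is Fuchsian, preserving a circle $C$. By Lemma \ref{lem:ET}, it suffices to find representations of $\pi_1W$ close to $\rho_0$ which send $\partial W$ to $(t,\theta)\mapsto(t+1,\theta+\eta)$.

Choose a simple closed geodesic in $W$ cutting off a one-holed torus $W_1$. Its holonomy is conjugate to a dilation of $\R^3$, so its centralizer contains a copy of $\mathsf{SO}(3)$. Choose a small element $g$ of this $\mathsf{SO}(3)$ with $gC\neq C$. Let $\rho_1$ be obtained from $\rho_0$ by conjugating by $g$ on $\pi_1W_1$, leaving the rest of $W$ unchanged. Then $\rho_1(\partial W)=\rho_0(\partial W)$.

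The infinitesimal centralizer of a nonelementary Fuchsian group in $\mathfrak{so}(4,1)$ is the line of rotations about its circle. The circles $C$ and $gC$ give different lines, so $\rho_1$ has trivial infinitesimal centralizer. Consequently the map $\rho\mapsto\rho(\partial W)$, a product of two commutators, is a submersion at $\rho_1$ \cite{Go84}. This gives the required representations for all small $\eta$.
\end{proof}

\begin{proposition}\label{prop:seifert}
For large $n$, each product piece $F\times\Sph^1$ has a finite cover with a M\"obius structure whose boundary tori have the models \eqref{eq:mixed} and \eqref{eq:clifford}, and which lies on the sides specified above.
\end{proposition}

\begin{proof}
Let $f$ be the fiber, and let $s_T=\partial F\cap T$ for each boundary torus $T$. Let $\psi_T$ denote the homomorphism $\theta$ of \eqref{eq:mixed} if $T$ is mixed, and the homomorphism $\varphi$ of \eqref{eq:clifford} otherwise. Changing its sign if necessary, which amounts to composing the model with a reflection, we have $\psi_T(f)=2\pi/n$ for one fixed orientation of $f$. We pass to the $n$-fold cover in the fiber direction. This is again $F\times\Sph^1$, and $\psi_T$ takes the value $2\pi$ on its fiber. The sum
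\[
\eta=\sum_T\psi_T(s_T)
\]
is $O(1/n)$.

As $F$ has genus at least three, it has a pants decomposition in which one curve cuts off a subsurface $W$ as in Lemma \ref{lem:twist}, and each pair of pants contains at most one curve $s_T$. Let $F_0$ be the closure of $F\smallsetminus W$. Give each pair of pants in $F_0$ a hyperbolic metric as follows. Each cuff interior to $F$ is a geodesic of length one. If $T$ is mixed, then $s_T$ is a geodesic of length $|\ell(s_T)|$. Otherwise $s_T$ is replaced by a cone point of angle $|\varphi'(s_T)|$.

These lengths and angles are nonzero, since $\ell$ and $\varphi'$ are nonzero and vanish on $f$. They are also $O(1/n)$, so each such pair of pants converges to one with a cusp. For large $n$, the $r_0$-neighborhoods of the short geodesics and cone points are therefore embedded and disjoint from the other cuffs. Removing them gives a hyperbolic structure on $F_0$.

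By the definition of $\eta$, there is a closed 1-form on $F_0$ with period $\psi_T(s_T)$ on each $s_T$ and period $\eta$ on $\partial W$, suitably oriented. Add to it the angle form of the fiber, with period $2\pi$. A primitive of this sum, together with the developing map of $F_0$, is an equivariant local diffeomorphism from the universal cover of $F_0\times\Sph^1$ to $\Hyp^2\times\Sph^1$. This defines a M\"obius structure.

By Observation \ref{obs:H2S1}, each torus $T$ has the required model, with the piece on the side away from the geodesic or cone point. The signs of $\ell$ and $\varphi'$ do not matter here, as they can be reversed by M\"obius transformations. In the same way, $\partial W\times\Sph^1$ has the model of Lemma \ref{lem:twist} with parameter $\pm\eta$, and $F_0\times\Sph^1$ lies on the side $\phi<0$. For large $n$ that lemma fills in $W\times\Sph^1$.
\end{proof}

\section{Conformally Flat Covers}\label{sec:covers}

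\begin{theorem}\label{thm:main}
Let $N$ be a closed orientable 3-manifold, none of whose prime summands is modeled on $\Nil$ or $\Sol$. Then some finite cover of $N$ admits a flat conformal structure.
\end{theorem}

\begin{proof}
First suppose that $N$ is prime and not geometric. Replace it by the cover of Lemma \ref{lem:prepare}. Cut this into its JSJ pieces, together with a collar of each hyperbolic or mixed torus. There are finitely many blocks, so we may choose one $n$ large enough for all of the following.
\begin{itemize}
\item Propositions \ref{prop:open} and \ref{prop:match} give M\"obius structures on the hyperbolic pieces.
\item Propositions \ref{prop:HH} and \ref{prop:HS} give M\"obius structures on finite covers of the collars.
\item Proposition \ref{prop:seifert} gives M\"obius structures on finite covers of the product pieces.
\end{itemize}
Each cutting torus has a looped model, the model \eqref{eq:mixed}, or the model \eqref{eq:clifford}. In every case the two adjacent blocks share this model and lie on opposite sides of it. Proposition \ref{prop:assembly} gives a finite cover with a M\"obius structure.

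Next suppose that $N$ is geometric. The geometries $\Sph^3$, $\mathbb E^3$, $\Hyp^3$, $\Sph^2\times\R$ and $\Hyp^2\times\R$ are conformally flat. A closed $\widetilde{\mathsf{SL}}_2$ manifold is finitely covered by circle bundles of Euler number $\pm1$ over surfaces of arbitrarily large genus. These are conformally flat once the genus is large \cite{GLT,Kui,Ka}.

Finally, let $N=N_1\#\cdots\#N_k$ with each $N_i$ prime, and choose conformally flat finite regular covers $N_i'\to N_i$. The kernel of $\pi_1N\to\prod_i\pi_1N_i/\pi_1N_i'$ defines a finite cover of $N$ which is a connected sum of copies of the $N_i'$ and of $\Sph^2\times\Sph^1$. It is conformally flat by \cite{Kul}.
\end{proof}

\noindent
Finite covers of $\Nil$ and $\Sol$ manifolds have the same geometry, and none of them is conformally flat \cite{Go83}. This proves the corollary in the summary.

\section{Applications}\label{sec:apps}

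Let $\langle\cdot,\cdot\rangle$ be the form of signature $(4,1)$ on $\R^5$, and let
\[
\mathcal X_\delta=\{z\in\R^5\smallsetminus0\mid\langle z,z\rangle=\delta\}.
\]
These level sets, with the action of $\mathsf O(4,1)$, form the family of geometries at the end of \cite{Tr}. Its members are hyperbolic space for $\delta<0$, the lightcone for $\delta=0$, and de Sitter space for $\delta>0$. We identify $\Sph^3$ with the space of future null rays, and $\Mob$ with the subgroup of $\mathsf O(4,1)$ preserving the future cone.

The passage from M\"obius structures to hyperbolic and de Sitter structures is classical \cite{Ep,Sc}. Combined with Theorem \ref{thm:main}, it realizes this family on manifolds.

\begin{theorem}\label{thm:transition}
Let $N$ be as in Theorem \ref{thm:main}. There are a finite cover $N'$ and a number $\delta_0>0$ such that $N'\times(0,\infty)$ has an $\mathcal X_\delta$ structure for each $|\delta|<\delta_0$. The developing maps vary smoothly with $\delta$, and the holonomy is constant.
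\end{theorem}

\begin{proof}
Let $N'$ be a conformally flat cover, and choose a metric in its conformal class. The developing map lifts to a unique map $\sigma$ into the future lightcone which induces this metric, and $\sigma$ is equivariant. Let $\nu$ be the unique null vector field along $\sigma$ which is orthogonal to the image of $d\sigma$ and satisfies $\langle\sigma,\nu\rangle=\frac12$. Set
\[
D_\delta(p,r)=e^r\sigma(p)+\delta e^{-r}\nu(p).
\]
Then $D_\delta$ is equivariant, and $\langle D_\delta,D_\delta\rangle=\delta$.

The image of $d\nu$ is orthogonal to both $\sigma$ and $\nu$. So $d\nu=d\sigma\circ B$ for an endomorphism $B$ of $TN'$, which is bounded by compactness. The derivative of $D_\delta$ in $p$ is $d\sigma\circ(e^r+\delta e^{-r}B)$. Its derivative in $r$ is $e^r\sigma-\delta e^{-r}\nu$, which does not lie in the image of $d\sigma$. Hence $D_\delta$ is a local diffeomorphism into $\mathcal X_\delta$ whenever $r>0$ and $|\delta|\,\|B\|<1$.
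\end{proof}

In the lightcone structure just constructed, each $N'\times\{r\}$ is transverse to the null rays. Conversely, a hypersurface transverse to the null rays of a lightcone structure inherits a M\"obius structure by projection to $\Sph^3$. So a closed orientable prime 3-manifold is virtually a cross section of this transition exactly when it is not modeled on $\Nil$ or $\Sol$.

Two questions remain. The developing maps built here are onto whenever there is a hyperbolic piece, and we do not know whether uniformizable structures always exist in some finite cover. We also do not know which nontrivial connected sums with a $\Nil$ or $\Sol$ summand are virtually conformally flat.

\begin{thebibliography}{99}\small

\bibitem{Ag} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

\bibitem{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{3-Manifold Groups}, European Mathematical Society, 2015.

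\bibitem{BDL} S. Ballas, J. Danciger and G.-S. Lee, \emph{Convex projective structures on nonhyperbolic three-manifolds}, Geom. Topol. 22 (2018).

\bibitem{Bon} F. Bonahon, \emph{Bouts des vari\'et\'es hyperboliques de dimension 3}, Ann. of Math. 124 (1986).

\bibitem{CDF} G. Calsamiglia, B. Deroin and S. Francaviglia, \emph{Branched projective structures with Fuchsian holonomy}, Geom. Topol. 18 (2014).

\bibitem{CEG} R. Canary, D. Epstein and P. Green, \emph{Notes on notes of Thurston}, London Math. Soc. Lecture Note Ser. 111, 1987.

\bibitem{CDW} D. Cooper, J. Danciger and A. Wienhard, \emph{Limits of geometries}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem{CF} D. Cooper and D. Futer, \emph{Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic 3-manifolds}, Geom. Topol. 23 (2019).

\bibitem{CL} D. Cooper and D. Long, \emph{Virtually Haken Dehn-filling}, J. Differential Geom. 52 (1999).

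\bibitem{CLR} D. Cooper, D. Long and A. Reid, \emph{Essential closed surfaces in bounded 3-manifolds}, J. Amer. Math. Soc. 10 (1997).

\bibitem{Ep} C. Epstein, \emph{Envelopes of horospheres and Weingarten surfaces in hyperbolic 3-space}, preprint, 1984.

\bibitem{GKM} D. Gallo, M. Kapovich and A. Marden, \emph{The monodromy groups of Schwarzian equations on closed Riemann surfaces}, Ann. of Math. 151 (2000).

\bibitem{Go83} W. Goldman, \emph{Conformally flat manifolds with nilpotent holonomy and the uniformization problem for 3-manifolds}, Trans. Amer. Math. Soc. 278 (1983).

\bibitem{Go84} W. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).

\bibitem{Go87} W. Goldman, \emph{Projective structures with Fuchsian holonomy}, J. Differential Geom. 25 (1987).

\bibitem{GLT} M. Gromov, H. B. Lawson and W. Thurston, \emph{Hyperbolic 4-manifolds and conformally flat 3-manifolds}, Publ. Math. IH\'ES 68 (1988).

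\bibitem{HW} F. Haglund and D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem{He} J. Hempel, \emph{Residual finiteness for 3-manifolds}, Ann. of Math. Stud. 111, 1987.

\bibitem{Ka} M. Kapovich, \emph{Flat conformal structures on 3-manifolds, I: The existence problem}, J. Differential Geom. 38 (1993).

\bibitem{Kui} N. Kuiper, \emph{Hyperbolic 4-manifolds and tesselations}, Publ. Math. IH\'ES 68 (1988).

\bibitem{Kul} R. Kulkarni, \emph{On the principle of uniformization}, J. Differential Geom. 13 (1978).

\bibitem{Luo} F. Luo, \emph{M\"obius structures on Seifert manifolds I}, J. Differential Geom. 42 (1995).

\bibitem{Ma} A. Marden, \emph{The geometry of finitely generated Kleinian groups}, Ann. of Math. 99 (1974).

\bibitem{NZ} W. Neumann and D. Zagier, \emph{Volumes of hyperbolic three-manifolds}, Topology 24 (1985).

\bibitem{PW} P. Przytycki and D. Wise, \emph{Mixed 3-manifolds are virtually special}, J. Amer. Math. Soc. 31 (2018).

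\bibitem{Sc} K. Scannell, \emph{Flat conformal structures and the classification of de Sitter manifolds}, Comm. Anal. Geom. 7 (1999).

\bibitem{Th79} W. Thurston, \emph{The Geometry and Topology of Three-Manifolds}, Princeton lecture notes, 1979.

\bibitem{Th86} W. Thurston, \emph{A norm for the homology of 3-manifolds}, Mem. Amer. Math. Soc. 59 (1986).

\bibitem{Tr} S. Trettel, \emph{Families of Geometries, Real Algebras, and Transitions}, Ph.D. thesis, University of California, Santa Barbara, 2019, arXiv:1910.02903.

\bibitem{WZ} H. Wilton and P. Zalesskii, \emph{Profinite properties of graph manifolds}, Geom. Dedicata 147 (2010).

\end{thebibliography}

\end{document}
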